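\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cf}{cf}

\begin{document}

\title[Universal Banach spaces and Boolean algebras]
{A universal Banach space yields a universal Boolean algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in ZFC that if some Banach space of density continuum contains an isomorphic copy of every Banach space of that density, then there is a universal Boolean algebra of cardinality continuum. Hence the existence of an isomorphically universal Banach space, of an isometrically universal Banach space, of a universal compact space and of a universal Boolean algebra are all equivalent. This answers questions of Brech and Koszmider. Each of these statements is moreover equivalent to the existence of universal models of cardinality continuum for all countable complete first order theories. The continuum can be replaced by any cardinal $2^\lambda$ with $\lambda$ infinite.
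\end{abstract}

\maketitle

\section{Introduction}

We write $K_A$ for the Stone space of a Boolean algebra $A$, and we identify the elements of $A$ with the clopen subsets of $K_A$. Banach spaces are real and compact spaces are Hausdorff.

Let $\kappa$ be an infinite cardinal. As in \cite{bk}, the symbols $\mathcal B_\kappa$, $\mathcal C_\kappa$ and $\mathcal A_\kappa$ stand for the Banach spaces, the compact spaces and the Boolean algebras whose density, weight or cardinality, respectively, does not exceed $\kappa$. A member of $\mathcal B_\kappa$ is isomorphically (isometrically) universal if it contains an isomorphic (linearly isometric) copy of every member. A member of $\mathcal C_\kappa$ is universal if it maps continuously onto every member, and a member of $\mathcal A_\kappa$ is universal if every member embeds into it. A complete first order theory $T$ has a universal model in $\kappa$ if its models of cardinality at most $\kappa$ all embed elementarily into one of them.

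A universal Boolean algebra gives a universal compact space $K$, and then $C(K)$ is isometrically universal (see Fact 1.1 of \cite{universal} and its proof). For $\kappa=2^\omega$ all these objects exist under CH. Their nonexistence is also consistent. This is due to A. Dow and K. P. Hart \cite{dowhart} for compact spaces, to S. Shelah and A. Usvyatsov \cite{su} for isometric embeddings, and to C. Brech and P. Koszmider \cite{universal} for isomorphic embeddings (see also \cite{dzamonja}). Two questions about reversing the implications in ZFC have been raised:
\begin{itemize}
\item Does the existence of an isometrically universal space for $\mathcal B_{2^\omega}$ imply the existence of a universal algebra for $\mathcal A_{2^\omega}$? This is the main question of \cite{bk}.
\item Does the existence of an isomorphically universal space for $\mathcal B_{2^\omega}$ imply the existence of an isometrically universal one? See Section 4 of \cite{unisur}.
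\end{itemize}
Brech and Koszmider showed in \cite{bk} that the obvious approach to the first question fails: if isometrically universal spaces exist, then one of them is $C(K_A)$ with $A$ not universal. We answer both questions positively. It turns out that an isomorphically universal Banach space produces universal objects of every first order kind.

\begin{theorem}\label{main}
Suppose that $\kappa=2^\lambda$ for an infinite cardinal $\lambda$, or that $\kappa=\kappa^\omega$ is regular and is not the successor of a singular cardinal. The following are equivalent:
\begin{enumerate}
\item There is an isomorphically universal Banach space for $\mathcal B_\kappa$.
\item There is an isometrically universal Banach space for $\mathcal B_\kappa$.
\item There is a universal compact space for $\mathcal C_\kappa$.
\item There is a universal Boolean algebra for $\mathcal A_\kappa$.
\item Every complete first order theory $T$ with $\kappa^{|T|}=\kappa$, in particular every countable one, has a universal model in $\kappa$.
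\end{enumerate}
\end{theorem}
\begin{proof}
Every member of $\mathcal A_\kappa$ embeds into an atomless member, and the theory of atomless Boolean algebras is countable and complete. So (5) implies (4). We have recalled that (4) implies (3) and (3) implies (2), and (2) trivially implies (1).

Assume (1). If $\kappa$ is the successor of a regular cardinal, then (5) is Proposition \ref{mainprop}. Suppose it is not. By Proposition \ref{singular}, $\kappa$ is regular, and by Proposition \ref{guessing}, $2^\theta\leq\kappa$ for every regular $\theta<\kappa$. Thus $2^\mu\leq\kappa$ for all $\mu<\kappa$, except possibly when $\mu$ is singular and $\kappa=\mu^+$. In that case $\kappa=2^\lambda$ by our hypothesis, so again
\[2^\mu=(2^{<\mu})^{\cf\mu}\leq(2^\lambda)^{\cf\mu}=2^\lambda\cdot 2^{\cf\mu}=\kappa.\]
Hence $\kappa^{<\kappa}=\kappa$. Every $T$ as in (5) has $|T|<\kappa$, so if its models are infinite, it has a saturated model of cardinality $\kappa$, which is universal (Section 5.1 of \cite{ck}).
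\end{proof}

\begin{corollary}
For $\kappa$ as above, the conditions of Theorem \ref{main} are equivalent to the existence of each of the following: a continuum which is universal for continua of weight at most $\kappa$; a C$^*$-algebra which is universal for C$^*$-algebras of density at most $\kappa$; a Banach lattice which is universal, under lattice isometries, for Banach lattices of density at most $\kappa$.
\end{corollary}
\begin{proof}
Each of these objects gives (2), because $X$ embeds isometrically into $C(B_{X^*})$ and the dual ball $B_{X^*}$ is a continuum in the weak$^*$ topology.

Assume (5). Take one large C$^*$-algebra (Banach lattice) $\mathfrak A$ containing copies of all those of density at most $\kappa$. View it as a first order structure with its operations, with rational (or Gaussian rational) scalars, and with predicates $\|x\|\leq q$ for $q\in\Q$. Let $N$ be a universal model in $\kappa$ of the theory of $\mathfrak A$. Divide the elements of $N$ of finite norm by those of infinitesimal norm and take the completion. The result is universal, since any $\kappa$ elements of $\mathfrak A$ lie in an elementary submodel of cardinality $\kappa$.

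For continua apply this to the unital C$^*$-algebra of the product of all continua of weight at most $\kappa$, one of each homeomorphism type. There every self-adjoint $x$ with $\|x^2-x\|\leq 1/8$ satisfies $\|x\|\leq 1/2$ or $\|1-x\|\leq 1/2$. This passes to $N$, so the resulting commutative unital C$^*$-algebra has no nontrivial projections. Its spectrum is the required continuum.
\end{proof}

The closest earlier transfer result known to us is due to M. Kojman and S. Shelah \cite{ks}: a universal model of a theory with the strict order property yields a universal linear order. They also used club guessing to exclude universal linear orders in many cardinals, and their method was applied to isometric embeddings in \cite{su}. It does not decide the case $\kappa=\mu^+<2^\mu$ with $2^{<\mu}\leq\kappa$, for instance $\kappa=2^\omega=\omega_2<2^{\omega_1}$, which is the essential case of Theorem \ref{main}. Banach spaces cannot be replaced by graphs in our theorem, because a universal graph in $\mu^+$ need not give even a universal linear order (Section 3 of \cite{spectrum}).

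The proof goes as follows. Given a universal space $U$, we fix a family $\MM$ of $\kappa$ sets and call a set amenable if all its small pieces belong to $\MM$. An embedding into $U$ has no reason to be amenable, but in Section 2 we show that certain sets derived from it are. In Section 3 we use them to attach to each finite increasing sequence of ordinals, in an amenable way, a filter concentrated near that sequence. In Section 4 these filters allow us to extend the elementary diagram of any model to an amenable complete theory. Such theories are branches of a single tree with $\kappa$ nodes, and amalgamation along this tree gives a universal model. Section 5 removes the remaining cardinals by more standard arguments.

The reflection arguments are in the tradition of \cite{ks}, and trees of approximations to models appear in \cite{spectrum, ds}. The stabilization in Lemma \ref{positive} is modelled on the nondistortion argument of R. C. James \cite{james}.

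Theorem \ref{main} compares the five statements; we do not address here whether they can hold when $2^{<\kappa}>\kappa$. We also leave open whether a universal linear order of cardinality $2^\omega$ is enough to obtain (5), and whether the theorem holds at all successors of singular strong limit cardinals.

Our set-theoretic terminology is that of \cite{jech} and our model-theoretic terminology is that of \cite{ck}. The cardinal $|T|$ is the number of formulas in the language of $T$, so it is infinite. We write $f[X]$ for an image, $f|X$ for a restriction and $1_X$ for a characteristic function. The cardinal $\chi$ is always regular and sufficiently large.

\section{Amenable sets and the dual ball}

In Sections 2--4 we fix a regular cardinal $\kappa$, an infinite cardinal $\tau$ with $\kappa^\tau=\kappa$, and an isomorphically universal space $U$ for $\mathcal B_\kappa$. Then $\kappa$ is uncountable and $|U|=\kappa$. Let $K$ be the dual ball of $U$ with the weak$^*$ topology.

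We also fix $\MM\prec H(\chi)$ of cardinality $\kappa$ which is closed under sequences of length $\tau$ and satisfies $\kappa+1\subseteq\MM$ and $U\in\MM$. Any further given parameter may be put into $\MM$. Every element of $\MM$ of cardinality at most $\kappa$ is a subset of $\MM$. The embeddings into $U$ considered later are chosen after $\MM$ and need not belong to it.

\begin{definition}
Let $I\in\MM$ and $|I|\leq\kappa$. A set $X\subseteq I$ is amenable if $X\cap Y\in\MM$ for every $Y\in\MM$ with $|Y|<\kappa$.
\end{definition}

\begin{lemma}\label{closure}
Let $I\in\MM$ and $|I|\leq\kappa$.
\begin{enumerate}
\item If $\Lambda\in\MM$, $|\Lambda|\leq\tau$ and $X_j\subseteq I$ is amenable for each $j\in\Lambda$, then $\{(j,x):j\in\Lambda,\ x\in X_j\}$ is amenable.
\item If $R_1,\dots,R_n$ are amenable relations on $I$, then every relation which is first order definable with parameters in $(I,R_1,\dots,R_n)$ is amenable.
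\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $Y\in\MM$ with $|Y|<\kappa$, the family $(X_j\cap Y)_{j\in\Lambda}$ belongs to $\MM$ by the closure of $\MM$ under sequences of length $\tau$.

(2) Take a surjection $e:\kappa\to I$ in $\MM$. For unboundedly many $\gamma<\kappa$, the substructure with universe $e[\gamma]$ is elementary and contains the parameters. It belongs to $\MM$ by amenability. So does the relation defined in it, and this is the restriction of the given relation to $e[\gamma]$.
\end{proof}

Thus a definition produces an amenable set if it mentions only finitely many amenable relations and its variables range over sets in $\MM$ of cardinality at most $\kappa$. Relations on such sets which belong to $\MM$ are amenable, so they may be used freely.

\begin{definition}
A function $g:K\to\R$ is tame if there is a sequence $(u_\gamma)_{\gamma<\kappa}$ in $U$ such that
\[g^\delta(\phi)=\lim_{\gamma\to\delta}\phi(u_\gamma)\]
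exists for every $\phi\in K$ and every limit ordinal $\delta\leq\kappa$, and $g=g^\kappa$.
\end{definition}

A tame function will always come with a fixed such sequence, which is not required to be in $\MM$. Tame functions form a linear space which contains the evaluations $\phi\mapsto\phi(u)$ for $u\in U$.

\begin{lemma}\label{reflection}
Let $g$ be tame with the sequence $(u_\gamma)_{\gamma<\kappa}$ and let $F\subseteq K$ be closed. Suppose that $M\prec H(\chi)$ contains $U$, $F$ and this sequence, and that $M\cap\kappa=\delta<\kappa$. Then, for every real $t$, the function $g$ exceeds $t$ somewhere on $F$ if and only if $g^\delta$ does.
\end{lemma}
\begin{proof}
If $g$ exceeds $t$ somewhere on $F$, there are a rational $q>t$, a point $\phi\in F$ and $\gamma_0<\kappa$ such that $\phi(u_\gamma)\geq q$ for all $\gamma\geq\gamma_0$. By elementarity we may choose $\phi$ and $\gamma_0$ in $M$, and then $g^\delta(\phi)\geq q$.

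Conversely, let $\phi\in F$ and $g^\delta(\phi)>t$. Choose a rational $q>t$ and $\gamma_0<\delta$ such that $\phi(u_\gamma)\geq q$ for $\gamma_0\leq\gamma<\delta$. The sequence of compact sets
\[F_\gamma=\{\psi\in F:\psi(u_\gamma)\geq q\},\qquad\gamma_0\leq\gamma<\kappa,\]
belongs to $M$, and all those with $\gamma\in M$ contain $\phi$. By elementarity the whole sequence has the finite intersection property. Any $\psi$ in its intersection satisfies $g(\psi)\geq q$.
\end{proof}

Let $\Sigma$ be the set of all finite subsets of $U\times\Q$. For $F\subseteq K$ and $s\in\Sigma$ put
\[F_s=\{\phi\in F:\phi(u)\geq q\text{ for all }(u,q)\in s\},\]
and define $F_s^\circ$ in the same way with strict inequalities. If $\phi\in O$ and $O$ is relatively open in $F$, then $\phi\in F_s^\circ\subseteq F_s\subseteq O$ for some $s\in\Sigma$.

\begin{proposition}\label{kernel}
Let $(h_n)_{n\in\N}$ be tame functions. There is a largest closed set $Z\subseteq K$ such that each nonempty relatively open subset of $Z$ meets $\{h_n>1/2\}$ for infinitely many $n$. For every tame $g$ and every real $t$, the set
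\[\{s\in\Sigma:g\geq t\text{ on }Z_s\}\]
is amenable. So are the sets $\{s:Z_s\neq\emptyset\}$ and $\{s:Z_s^\circ\neq\emptyset\}$.
\end{proposition}
\begin{proof}
For a closed $F\subseteq K$ put
\[F'=\bigcap_{m\in\N}\overline{\{\phi\in F:h_n(\phi)>1/2\text{ for some }n\geq m\}}.\]
This operation is monotone, and the property required of $Z$ says that $Z'=Z$. Let $K^{(\rho)}$ be its transfinite iterates starting from $K$, with intersections at limit stages. They stabilize at the largest fixed point $Z$.

Any subset of $\Sigma$ of cardinality less than $\kappa$ is included in some $M\prec H(\chi)$ with the following properties: $\delta=M\cap\kappa$ is an ordinal of countable cofinality, and $M$ contains $U$, the sequence for $g$, the family of sequences for the $h_n$, and a bijection $e:\kappa\to U$ which belongs to $\MM$. Fix such an $M$. Then $Y=U\cap M=e[\delta]$ belongs to $\MM$, and so does $\Sigma\cap M$. Let $\pi:K\to\R^Y$ be given by $\pi(\phi)=\phi|Y$.

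Since $\cf\delta=\omega$, the function $g^\delta$ and the sequence $(h_n^\delta)_{n\in\N}$ are defined from countably many vectors of $Y$. Hence they belong to $\MM$. These functions are constant on the fibres of $\pi$, so we may consider them on $\pi[K]$. For closed $L\subseteq\pi[K]$ define $L'$ as above, using $h_n^\delta$ in place of $h_n$. Let $L_0$ be the largest fixed point of this operation. Then $L_0\in\MM$. We claim that $\pi[Z]=L_0$.

Let $F\in M$ be closed. Lemma \ref{reflection}, applied to $F_s$ for all $s\in\Sigma\cap M$, shows that the sets $\pi[F\cap\{h_n>1/2\}]$ and $\pi[F]\cap\{h_n^\delta>1/2\}$ have the same closure. As $\pi$ commutes with closures and with decreasing intersections of compact sets, we get
\begin{equation}\label{commute}
\pi[F']=\pi[F]'.
\end{equation}
Taking $F=Z$, we see that $\pi[Z]\subseteq L_0$.

Next we prove by induction on the ordinals $\rho\in M$ that $L_0\subseteq\pi[K^{(\rho)}]$. The successor step follows from \eqref{commute}. Let $\rho\in M$ be a limit ordinal and suppose that $y\in L_0\setminus\pi[K^{(\rho)}]$. There is $s\in\Sigma\cap M$ such that $\pi^{-1}[\{y\}]\subseteq K_s$ and $K_s\cap K^{(\rho)}=\emptyset$. By compactness $K_s\cap K^{(\rho')}=\emptyset$ for some $\rho'<\rho$. The least such $\rho'$ is in $M$, which contradicts the inductive hypothesis. As $Z=K^{(\rho)}$ for some $\rho\in M$, the claim follows.

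For $s\in\Sigma\cap M$, Lemma \ref{reflection} applied to $-g$ shows that $g\geq t$ on $Z_s$ if and only if $g^\delta\geq t$ on $Z_s$. By the claim this means that $g^\delta\geq t$ on $K_s\cap\pi^{-1}[L_0]$. So the set of such $s\in\Sigma\cap M$ belongs to $\MM$, which proves amenability.

Taking $g=0$ and $t=1$ we see that $\{s:Z_s=\emptyset\}$ is amenable. Finally, $Z_s^\circ\neq\emptyset$ if and only if $Z_r\neq\emptyset$ for some $r$ obtained from $s$ by strictly increasing all its rationals, so Lemma \ref{closure} applies.
\end{proof}

\section{Filters induced by an isomorphic embedding}

Suppose that for each $k\geq1$ we are given an algebra $A_k$ of subsets of $\kappa^k$ which has cardinality $\kappa$ and contains the sets $\{\bar\beta\in\kappa^k:\beta_l<\gamma\}$ for $l<k$ and $\gamma<\kappa$. These algebras need not be in $\MM$.

Let $\Omega$ be the set of all nondecreasing sequences $x:\N\to\kappa$. For $a\in A_k$ and $\bar n\in\N^k$ put
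\[a^{\bar n}=\{x\in\Omega:(x(n_0),\dots,x(n_{k-1}))\in a\}.\]
Let $A$ be the algebra generated by all these sets. It has cardinality $\kappa$, and each of its elements depends on finitely many coordinates. It contains the sets $b_{n,\gamma}=\{x\in\Omega:x(n)<\gamma\}$, which increase with $\gamma$ and decrease with $n$. In the Stone space $K_A$ consider the decreasing sequence of open sets
\[G_n=\bigcup_{\gamma<\kappa}b_{n,\gamma}.\]

By universality there is a bounded linear operator $J:C(K_A)\to U$ with $\|Jw\|\geq\|w\|$ for all $w$. For $\phi\in K$ let $\nu_\phi=J^*\phi$, a signed Radon measure on $K_A$ of norm at most $\|J\|$. For every open $V\subseteq K_A$ the function $\phi\mapsto|\nu_\phi|(V)$ is lower semicontinuous, being the supremum of $\phi(Jw)$ over all continuous $w$ with $|w|\leq1_V$.

Radon measures are continuous along increasing unions of open sets. So for each $w\in C(K_A)$ the function $\phi\mapsto\int_{G_n}w\,d\nu_\phi$ is tame, with the sequence $u_\gamma=J(w1_{b_{n,\gamma}})$. In particular
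\[h_n(\phi)=\nu_\phi(G_n\setminus G_{n+1})\]
is tame. Let $Z$ be the set given by Proposition \ref{kernel} for these functions.

\begin{lemma}\label{nonempty}
$Z$ is nonempty.
\end{lemma}
\begin{proof}
The set of all $\phi\in K$ such that $\nu_\phi$ is a Dirac measure is closed. By the Hahn--Banach theorem, the natural continuous map from this set to $K_A$ is onto. Let $F$ be a minimal closed subset which is still mapped onto $K_A$. We show that $F\subseteq Z$.

Let $O$ be a nonempty relatively open subset of $F$. By minimality the image of $F\setminus O$ misses some nonempty $a\in A$, so the image of $O$ includes $a$. Fix a sequence $x\in\Omega$ belonging to $a$, and let $n$ be so large that $a$ depends only on the coordinates up to $n$. The clopen sets $(a\cap b_{n,x(n)+1})\setminus b_{n+1,\gamma}$ for $\gamma<\kappa$ are nonempty and decreasing. Hence $a$ meets $G_n\setminus G_{n+1}$ in $K_A$, and so $h_n$ takes the value $1$ on $O$.
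\end{proof}

The next lemma provides a substitute for the positivity which isomorphisms lack. On a part of $Z$, multiplication by one function makes all the measures $\nu_\phi$ almost positive, and almost all of the resulting mass can be moved.

\begin{lemma}\label{positive}
There is a real $p\geq1/2$ with the following property. For every $\eps>0$ there are an open $V\subseteq K_A$, a function $w\in C(K_A)$ and $s_*\in\Sigma$ with $Z_{s_*}^\circ\neq\emptyset$ such that the measures $m_\phi(B)=|\nu_\phi|(B\cap V)$ satisfy:
\begin{enumerate}
\item For every $\phi\in Z_{s_*}$ and every Borel $B\subseteq K_A$,
\[p-\eps<m_\phi(K_A)<p+\eps,\qquad m_\phi(B)-2\eps<\int_Bw\,d\nu_\phi\leq m_\phi(B).\]
\item For every nonempty relatively open $O\subseteq Z_{s_*}^\circ$ and every $\alpha<\kappa$ there are $n\in\N$ and a nonempty relatively open $O'\subseteq O$ such that for all $\phi\in O'$,
\[m_\phi(b_{n,\alpha})<2\eps,\qquad m_\phi(G_n)>p-\eps.\]
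\end{enumerate}
\end{lemma}
\begin{proof}
Consider the open subsets of $K_A$
\[V_{n,\alpha}=G_n\cap\bigcup_{j\in\N}(K_A\setminus b_{j,\alpha}).\]
They decrease in both indices, and $V_{n,\alpha}\supseteq G_j\setminus G_{j+1}$ for all $j\geq n$. Put
\[p=\inf_{O,n,\alpha}\ \sup_{\phi\in O}|\nu_\phi|(V_{n,\alpha}),\]
where $O$ ranges over the nonempty relatively open subsets of $Z$. By Lemma \ref{nonempty} and the defining property of $Z$, we have $1/2\leq p\leq\|J\|$.

Choose $O_0$ and $V=V_{n_0,\alpha_0}$ such that $|\nu_\phi|(V)<p+\eps$ on $O_0$. By the definition of $p$, some $\phi_0\in O_0$ has $|\nu_{\phi_0}|(V)>p-\eps$. Take a continuous $w$ with $|w|\leq1_V$ and $\phi_0(Jw)>p-\eps$. Then take $s_*$ such that
\[\phi_0\in Z_{s_*}^\circ\subseteq Z_{s_*}\subseteq\{\phi\in O_0:\phi(Jw)>p-\eps\}.\]
For $\phi\in Z_{s_*}$ the measure $m_\phi-w\nu_\phi$ is positive and has total mass less than $2\eps$. This gives (1).

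In (2) we may assume that $\alpha\geq\alpha_0$. By the definition of $p$, some $\phi\in O$ has $m_\phi(V_{n_0,\alpha})>p-\eps$. The sets $K_A\setminus b_{j,\alpha}$ increase with $j$, so there is $n\geq n_0$ such that
\[O_1=\{\phi\in O:m_\phi(K_A\setminus b_{n,\alpha})>p-\eps\}\]
is nonempty. It is relatively open by lower semicontinuity, and $m_\phi(b_{n,\alpha})<2\eps$ on $O_1$ by (1). Since $V_{n,\alpha}\subseteq V\cap G_n$, the definition of $p$ also shows that the relatively open set $O'=\{\phi\in O_1:m_\phi(G_n)>p-\eps\}$ is nonempty.
\end{proof}

\begin{proposition}\label{filters}
Given the algebras $A_k$, there are a function $f:\kappa\to\kappa$ and proper filters $\FF_{\bar\alpha}\subseteq A_k$, for all $k\geq1$ and all strictly increasing $\bar\alpha\in\kappa^k$, such that:
\begin{enumerate}[(i)]
\item $\{\bar\alpha:a\in\FF_{\bar\alpha}\}$ is amenable for each $a\in A_k$;
\item $\{\bar\beta:\beta_l<f(\alpha_l)\}\in\FF_{\bar\alpha}$ for each $l<k$;
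\item $\{\bar\beta:\beta_l\geq\gamma\}\in\FF_{\bar\alpha}$ whenever $l<k$ and $f(\gamma)\leq\alpha_l$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix an enumeration $(s_\zeta)_{\zeta<\kappa}$ of $\Sigma$ and a well-ordering of $\Sigma\times\N$, both in $\MM$. We first work with a fixed rational $\eps>0$ and the objects of Lemma \ref{positive}. Put
\[g_n(\phi)=\int_{G_n}w\,d\nu_\phi,\qquad P_n(t)=\{s\in\Sigma:s\supseteq s_*\text{ and }g_n\geq t\text{ on }Z_s\}.\]
If $s\in P_n(t)$, then $m_\phi(G_n)\geq t$ on $Z_s$. So the increasing open sets $\{\phi:m_\phi(b_{n,\gamma})>t-\eps\}$ cover the compact set $Z_s$. Therefore, for all sufficiently large $\gamma<\kappa$,
\begin{equation}\label{uniform}
m_\phi(b_{n,\gamma})>t-\eps\quad\text{for all }\phi\in Z_s.
\end{equation}

Call a pair $(s,n)$ \emph{$\alpha$-good} if $Z_s^\circ\neq\emptyset$, $s\in P_n(p-3\eps)$, and
\[Z_{s\cup s_\zeta}=\emptyset\quad\text{whenever }\zeta<\alpha\text{ and }s_\zeta\in P_n(3\eps).\]
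By Proposition \ref{kernel} and Lemma \ref{closure}, this is an amenable relation between $s$, $n$ and $\alpha$.

We claim that for every $\alpha<\kappa$ and every $r\supseteq s_*$ with $Z_r^\circ\neq\emptyset$ there is an $\alpha$-good pair $(s,n)$ with $s\supseteq r$. By \eqref{uniform} and the regularity of $\kappa$, there is $\alpha'<\kappa$ such that $m_\phi(b_{n,\alpha'})>2\eps$ on $Z_{s_\zeta}$ whenever $n\in\N$, $\zeta<\alpha$ and $s_\zeta\in P_n(3\eps)$. Apply Lemma \ref{positive}(2) to $Z_r^\circ$ and $\alpha'$, obtaining $n$ and $O'$. Choose $s\supseteq r$ with $\emptyset\neq Z_s^\circ\subseteq Z_s\subseteq O'$. On $Z_s$ we have $g_n>p-3\eps$ and $m_\phi(b_{n,\alpha'})<2\eps$, so $(s,n)$ is $\alpha$-good.

Given $\alpha_0<\dots<\alpha_{k-1}$, put $r_{-1}=s_*$ and, for $l<k$, let $(r_l,n_l)$ be the least $\alpha_l$-good pair with $r_l\supseteq r_{l-1}$. Write $r=r_{k-1}$ and $\bar n=(n_0,\dots,n_{k-1})$. For fixed $k$, the graph of the map $\bar\alpha\mapsto(r,\bar n)$ is amenable by Lemma \ref{closure}(2). For $a\in A_k$ define
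\[\sigma^\eps_{\bar\alpha}(a)=\sup_{\phi\in Z_r}m_\phi(a^{\bar n}),\qquad
\tilde\sigma^\eps_{\bar\alpha}(a)=\sup_{\phi\in Z_r}\phi\bigl(J(w1_{a^{\bar n}})\bigr).\]
The function $\sigma^\eps_{\bar\alpha}$ is monotone and subadditive, it vanishes at $\emptyset$, and $\sigma^\eps_{\bar\alpha}(\kappa^k)>p-\eps$. By Lemma \ref{positive}(1) it differs from $\tilde\sigma^\eps_{\bar\alpha}$ by at most $2\eps$.

For fixed $a$, $\bar n$ and $q\in\Q$, the set of all $s$ such that $\phi(J(w1_{a^{\bar n}}))\leq q$ on $Z_s$ is amenable by Proposition \ref{kernel}. There are only countably many $\bar n$ and $q$, so Lemma \ref{closure} shows that for each $a\in A_k$,
\begin{equation}\label{values}
\{(\bar\alpha,q):q\in\Q,\ \tilde\sigma^\eps_{\bar\alpha}(a)\leq q\}\quad\text{is amenable.}
\end{equation}

We now find $f_\eps:\kappa\to\kappa$ such that
\begin{align}
\sigma^\eps_{\bar\alpha}(\{\bar\beta:\beta_l\geq f_\eps(\alpha_l)\})&\leq5\eps,\label{upper}\\
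\sigma^\eps_{\bar\alpha}(\{\bar\beta:\beta_l<\gamma\})&\leq7\eps\quad\text{whenever }f_\eps(\gamma)\leq\alpha_l.\label{lower}
\end{align}
Both conditions persist when $f_\eps$ is increased, so we treat them separately.

The pair $(r_l,n_l)$ depends only on $\alpha_0<\dots<\alpha_l$. Hence fewer than $\kappa$ such pairs occur for a given value of $\alpha_l$. By \eqref{uniform} we may choose $f_\eps(\alpha_l)$ so that, for all of them, $m_\phi(b_{n_l,f_\eps(\alpha_l)})>p-4\eps$ on $Z_{r_l}$. As $m_\phi(K_A)<p+\eps$ and $Z_r\subseteq Z_{r_l}$, this gives \eqref{upper}.

For \eqref{lower} consider
\[s(n,\gamma)=s_*\cup\{(J(w1_{b_{n,\gamma}}),5\eps)\}.\]
On $Z_{s(n,\gamma)}$ we have $m_\phi(G_n)\geq5\eps$, so $s(n,\gamma)\in P_n(3\eps)$. Let $f_\eps(\gamma)$ exceed the indices of all the $s(n,\gamma)$, $n\in\N$, in our enumeration. If $f_\eps(\gamma)\leq\alpha_l$, then goodness makes $Z_{r_l}$ disjoint from $Z_{s(n_l,\gamma)}$. So on $Z_{r_l}$ we have $\phi(J(w1_{b_{n_l,\gamma}}))<5\eps$, and hence $m_\phi(b_{n_l,\gamma})<7\eps$.

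Finally, carry this out for $\eps=1/j$, $j\geq1$. Put $f=\sup_jf_{1/j}$ and
\[\FF_{\bar\alpha}=\{a\in A_k:\lim_{j\to\infty}\sigma^{1/j}_{\bar\alpha}(\kappa^k\setminus a)=0\}.\]
This is a filter, and it is proper because $p\geq1/2$. Conditions (ii) and (iii) follow from \eqref{upper} and \eqref{lower}. The filter does not change if $\sigma$ is replaced by $\tilde\sigma$, so (i) follows from \eqref{values} and Lemma \ref{closure}.
\end{proof}

\section{Universal models at successors of regular cardinals}

In this section $\kappa=\mu^+$, where $\mu$ is regular. We start with a classical coherent family, a form of the construction of a $\mu^+$-Aronszajn tree (compare \cite{walks}).

\begin{lemma}\label{coherent}
There are sets $D(\delta,i)\subseteq\delta$ of cardinality less than $\mu$, for $\delta<\kappa$ and $i<\mu$, such that whenever $\xi<\delta<\kappa$, all sufficiently large $i<\mu$ satisfy
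\[\xi\in D(\delta,i)\quad\text{and}\quad D(\delta,i)\cap\xi=D(\xi,i).\]
\end{lemma}
\begin{proof}
Put $D(0,i)=\emptyset$ and $D(\delta+1,i)=D(\delta,i)\cup\{\delta\}$. For a limit $\delta$ take an increasing continuous cofinal sequence $(\delta_j)_{j<\cf\delta}$ with $\delta_0=0$, and put
\[D(\delta,i)=\bigcup\{D(\delta_{j+1},i)\setminus\delta_j:j<\min(i,\cf\delta)\}.\]
This set has cardinality less than $\mu$ by regularity. For fixed $j$, fewer than $\mu$ instances of the inductive hypothesis show that $D(\delta,i)\cap\delta_j=D(\delta_j,i)$ for all large $i$. The assertion for $\delta$ follows.
\end{proof}

Let $T$ be a complete theory with $\kappa^{|T|}=\kappa$. We take $\tau=|T|$ and assume that $T$ and its language belong to $\MM$. Let $\Phi\in\MM$ be the set of sentences of the language expanded by new constants $c_\xi$, $\xi<\kappa$. If $N$ is a model of $T$, $X\subseteq\kappa$ and $z:X\to N$, then the \emph{diagram of $z$} is the set of those sentences of $\Phi$ which use $c_\xi$ only for $\xi\in X$ and which hold in $N$ when $c_\xi$ is interpreted as $z(\xi)$.

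\begin{lemma}\label{finite}
Let $N$ be a model of $T$ with $|N|\leq\kappa$. There are $X\subseteq\kappa$, a surjection $z:X\to N$ and sets $\Delta_F\subseteq\Phi$, for finite $F\subseteq\kappa$, such that:
\begin{enumerate}
\item $\{(F,\psi):\psi\in\Delta_F\}$ is amenable;
\item $T\cup\Delta_F$ is consistent;
\item $\Delta_F$ includes the diagram of $z|(F\cap X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S=\{\xi<\kappa:\cf\xi=\mu\}$. Splitting $S$ into stationary sets, choose $z:\kappa\to N$ which takes each value on a stationary subset of $S$. For each $\eta\in S$ fix a nondecreasing unbounded function $\ell_\eta:\eta\to\mu$. For $\eta\in S$ and $\delta,\beta_0,\beta<\kappa$ put
\[d_{\eta,\delta}(\beta_0,\beta)=\min\bigl(D(\delta,\ell_\eta(\beta_0))\setminus\beta\bigr),\]
with the value $0$ if the right side is undefined. For a formula $\varphi(x_1,\dots,x_k)$ of the language of $T$, where $k\geq0$, let $a(\eta,\delta,\varphi)$ be the set of all $(\beta_0,\dots,\beta_k)\in\kappa^{k+1}$ such that
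\[N\models\varphi\bigl(z(d_{\eta,\delta}(\beta_0,\beta_1)),\dots,z(d_{\eta,\delta}(\beta_0,\beta_k))\bigr).\]
There are at most $\kappa$ such sets. Apply Proposition \ref{filters} to algebras which contain all of them. Let $E$ be the club of limit ordinals closed under $f$. Fix $\eta\in E\cap S$ and put
\[S'=S\setminus(\eta+1),\qquad X=E\cap S'.\]
Then $z$ maps $X$ onto $N$, and $z|X$ will be our surjection.

Let $F=\{\xi_1<\dots<\xi_k\}\subseteq S'$. We say that a statement holds for \emph{almost all} $\bar\alpha$ if it holds for all large $\alpha_0<\eta$, for all large $\alpha_1<\xi_1$, \dots, for all large $\alpha_k<\xi_k$, with the quantifiers in this order. This defines a proper filter, and almost all $\bar\alpha$ are strictly increasing. Take $\gamma\in E$ with $F\subseteq\gamma$, take $\delta>\gamma$, and put
\[\Delta_F=\{\varphi(c_{\xi_1},\dots,c_{\xi_k}):a(\eta,\delta,\varphi)\in\FF_{\bar\alpha}\text{ for almost all }\bar\alpha\}.\]
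For an arbitrary finite $F\subseteq\kappa$ put $\Delta_F=\Delta_{F\cap S'}$.

The definition does not depend on $\delta$. Indeed, let $\gamma$ be the least possible and let $\gamma<\delta<\delta'$. By Lemma \ref{coherent} there is $\gamma_0<\eta$ such that $\gamma\in D(\delta,i)=D(\delta',i)\cap\delta$ for all $i\geq\ell_\eta(\gamma_0)$. Then $a(\eta,\delta,\varphi)$ and $a(\eta,\delta',\varphi)$ have the same intersection with $[\gamma_0,\eta)\times\gamma^k$. Since $\eta,\gamma\in E$, conditions (ii) and (iii) show that this product belongs to $\FF_{\bar\alpha}$ for almost all $\bar\alpha$.

To prove (1), fix $\gamma\in E$ above $\eta$. We may use the same $\delta=\gamma+1$ for all $F\subseteq\gamma$. By (i), each of the sets
\[\{\bar\alpha\in\gamma^{k+1}:a(\eta,\delta,\varphi)\in\FF_{\bar\alpha}\}\]
belongs to $\MM$. They form a family indexed by $|T|$ formulas, so the whole family belongs to $\MM$. The sequence $(\Delta_F)_{F\in[\gamma]^{<\omega}}$ is definable from this family and from $\gamma$, $\eta$ and $S$. So it belongs to $\MM$ as well.

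For (2), take finitely many sentences of $\Delta_F$. The corresponding sets $a(\eta,\delta,\varphi)$ belong to one proper filter $\FF_{\bar\alpha}$. A point of their intersection gives a tuple in $N$ which satisfies all these sentences.

For (3), we may assume that $F=\{\xi_1<\dots<\xi_k\}\subseteq S'$. Choose $\gamma_0<\eta$ such that $F\subseteq D(\delta,i)$ for all $i\geq\ell_\eta(\gamma_0)$. Let $f(\gamma_0)\leq\alpha_0<\eta$. As $f(\alpha_0)<\eta$, the set
\[Y=\bigcup\{D(\delta,i):i\leq\ell_\eta(f(\alpha_0))\}\]
has cardinality less than $\mu$. For each $l$ with $\xi_l\in X$, use $\cf\xi_l=\mu$ to find $\gamma_l<\xi_l$ with $Y\cap[\gamma_l,\xi_l)=\emptyset$. For these $l$ we have $\xi_l\in E$, so $f(\gamma_l)<\xi_l$. If $\bar\alpha$ is increasing and $f(\gamma_l)\leq\alpha_l<\xi_l$ for these $l$, then by (ii) and (iii) the filter $\FF_{\bar\alpha}$ contains
\[\{\bar\beta:\gamma_0\leq\beta_0<f(\alpha_0),\text{ and }\gamma_l\leq\beta_l<\xi_l\text{ whenever }\xi_l\in X\}.\]
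On this set $d_{\eta,\delta}(\beta_0,\beta_l)=\xi_l$ whenever $\xi_l\in X$. Hence it is included in $a(\eta,\delta,\varphi)$ for every sentence $\varphi(c_{\xi_1},\dots,c_{\xi_k})$ of the diagram of $z|(F\cap X)$.
\end{proof}

The set $X$ need not be amenable. What matters is that (1) and (2) hold for all finite $F$, whether or not they are included in $X$.

\begin{lemma}\label{complete}
With $z:X\to N$ as in Lemma \ref{finite}, there is an amenable complete consistent theory $q\subseteq\Phi$ which includes $T$ and the diagram of $z$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the set of all $\psi\in\Phi$ such that every finite subset of $\kappa$ is included in a finite $F$ for which $T\cup\Delta_F\cup\{\psi\}$ is consistent. Consistency is a statement about finite subsets, and the set of finite subsets of $\Phi$ consistent with $T$ belongs to $\MM$. So $\Gamma$ is amenable by Lemma \ref{closure}(2).

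The set $\Gamma$ contains the tautologies and is closed under logical weakening. Its members are consistent with $T$. If $\psi\in\Gamma$ and $\psi'\in\Phi$, then $\psi\wedge\psi'\in\Gamma$ or $\psi\wedge\neg\psi'\in\Gamma$. By Lemma \ref{finite}(3), the negation of a sentence from the diagram of $z$ is never in $\Gamma$.

Fix an enumeration $(\psi_\zeta)_{\zeta<\kappa}$ of $\Phi$ in $\MM$. By the above properties we can recursively choose one of $\psi_\zeta$ and $\neg\psi_\zeta$ so that all finite conjunctions of chosen sentences are in $\Gamma$. We choose $\psi_\zeta$ whenever this is possible. The chosen sentences form a complete consistent theory $q$ which includes $T$ and the diagram of $z$.

For $\gamma<\kappa$, the first $\gamma$ steps use only the intersection of $\Gamma$ with a set in $\MM$ of cardinality less than $\kappa$. So the sequence of the first $\gamma$ choices belongs to $\MM$, and $q$ is amenable.
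\end{proof}

\begin{proposition}\label{mainprop}
Suppose that $\kappa$ is the successor of a regular cardinal and that there is an isomorphically universal space for $\mathcal B_\kappa$. Then every complete theory $T$ with $\kappa^{|T|}=\kappa$ has a universal model in $\kappa$.
\end{proposition}
\begin{proof}
Choose $\MM$ as above. For $\gamma<\kappa$ let $\Phi_\gamma$ consist of the sentences of $\Phi$ which use $c_\xi$ only for $\xi\leq\gamma$. Then $\Phi_\gamma\in\MM$ and $|\Phi_\gamma|<\kappa$. Let $Q_\gamma$ be the set of all complete consistent extensions of $T$ in $\Phi_\gamma$ which belong to $\MM$. If $q\in Q_\gamma$ and $\xi\leq\gamma$, then $q\cap\Phi_\xi\in Q_\xi$.

Work in a $\kappa$-saturated model of $T$. By induction on $\gamma$ choose an element $e_q$ for each $q\in Q_\gamma$ so that $q$ holds when $c_\xi$ is interpreted as $e_{q\cap\Phi_\xi}$ for all $\xi\leq\gamma$. Saturation makes this possible, because the elements chosen earlier satisfy all sentences of $q$ which do not mention $c_\gamma$. As $|\MM|=\kappa$, all the $e_q$ lie in an elementary submodel $N^*$ of cardinality at most $\kappa$.

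Let $N$ be any model of $T$ with $|N|\leq\kappa$. Take $z:X\to N$ and $q$ from Lemmas \ref{finite} and \ref{complete}. By amenability $q\cap\Phi_\xi\in Q_\xi$ for every $\xi<\kappa$. So $q$ holds in $N^*$ when each $c_\xi$ is interpreted as $e_{q\cap\Phi_\xi}$. Since $q$ includes the diagram of $z$, the map $z(\xi)\mapsto e_{q\cap\Phi_\xi}$, for $\xi\in X$, is a well-defined elementary embedding of $N$ into $N^*$.
\end{proof}

\section{The remaining cardinals}

The first argument below is the club guessing argument of \cite{ks}, with Proposition \ref{filters} taking the place of the invariants of linear orders.

\begin{proposition}\label{guessing}
If $\kappa=\kappa^\omega$ and $\theta$ are regular and $\theta^+<\kappa<2^\theta$, then there is no isomorphically universal space for $\mathcal B_\kappa$.
\end{proposition}
\begin{proof}
Suppose there is one, and fix $\MM$ as in Section 2 with $\tau=\omega$. We use Shelah's club guessing theorem (Chapter III of \cite{cardinal}). As $\theta^+<\kappa$, it gives clubs $C_\delta\subseteq\delta$ of order type $\theta$, for $\delta<\kappa$ of cofinality $\theta$, such that every club of $\kappa$ includes some $C_\delta$. Take such a sequence in $\MM$, and let $(\zeta^\delta_i)_{i<\theta}$ be the increasing enumeration of $C_\delta$.

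Choose $x\subseteq\theta$ with $x\notin\MM$ and put
\[a_\delta=\bigcup_{i\in x}[\zeta^\delta_{2i},\zeta^\delta_{2i+2}).\]
Apply Proposition \ref{filters} with all the $a_\delta$ in $A_1$. Find $\delta$ such that every element of $C_\delta$ is closed under $f$. For $\alpha=\zeta^\delta_{2i+1}$, conditions (ii) and (iii) give $[\zeta^\delta_{2i},\zeta^\delta_{2i+2})\in\FF_\alpha$. So $a_\delta\in\FF_\alpha$ if and only if $i\in x$. By (i) the set $\{\alpha\in C_\delta:a_\delta\in\FF_\alpha\}$ belongs to $\MM$. Hence $x\in\MM$, a contradiction.
\end{proof}

\begin{proposition}\label{singular}
If $\kappa=2^\lambda$ is singular, then there is no isomorphically universal space for $\mathcal B_\kappa$.
\end{proposition}
\begin{proof}
Let $U\in\mathcal B_\kappa$ and $\theta=\cf\kappa$. Since $|U^\lambda|\leq\kappa$, we can write $U^\lambda=\bigcup_{i<\theta}L_i$ with $|L_i|<\kappa$. For $y_1,\dots,y_n\in U^\lambda$ put
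\[r(y_1,\dots,y_n)=\{\eta<\lambda:\|y_1(\eta)+\dots+y_n(\eta)\|\geq n\}.\]
For each $i<\theta$ choose $r_i\subseteq\lambda$ which is not the value of $r$ at any finite sequence from $L_i$.

As $\theta$ is regular, a theorem of S. Todor\v{c}evi\'c \cite{pairs} gives $c:[\theta^+]^2\to\theta$ which takes all values on the pairs from any set of cardinality $\theta^+$. Let $I$ be the set of all $(\eta,H)$ such that $\eta<\lambda$, $H\subseteq\theta^+$ is finite, and $\eta\in r_{c(\alpha,\beta)}$ for all distinct $\alpha,\beta\in H$. For $\alpha<\theta^+$ and $\eta<\lambda$ let $x_{\alpha,\eta}\in\ell_\infty(I)$ be the characteristic function of $\{(\eta',H)\in I:\eta'=\eta,\ \alpha\in H\}$. The closed linear span $X$ of these vectors belongs to $\mathcal B_\kappa$.

Suppose that $J:X\to U$ is bounded and linear and that $\|Jx\|\geq\|x\|$ for all $x$. Put $y_\alpha=(Jx_{\alpha,\eta})_{\eta<\lambda}$. For some $i$ the set $B=\{\alpha:y_\alpha\in L_i\}$ has cardinality $\theta^+$. By the choice of $c$ and the Erd\H{o}s--Dushnik--Miller theorem $\theta^+\to(\theta^+,\omega)^2$ (see \cite{jech}), $B$ has an infinite subset on whose pairs $c$ is constantly $i$. Take distinct elements $\alpha_1,\dots,\alpha_n$ of this subset with $n>\|J\|$. The norm of $x_{\alpha_1,\eta}+\dots+x_{\alpha_n,\eta}$ is $n$ if $\eta\in r_i$, and it is $1$ otherwise. Hence $r(y_{\alpha_1},\dots,y_{\alpha_n})=r_i$, contrary to the choice of $r_i$. So $X$ does not embed into $U$.
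\end{proof}

\end{document}
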